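\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^2}
\def\K{\mathcal{K}}
\def\bv{\bar v}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Soliton Resolution for the Spinning Abraham Electron]{Cherenkov Braking and Soliton Resolution for the Spinning Abraham Electron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abraham's model describes a rigid charged ball that moves and spins in its own Maxwell field. Its Newtonian equations allow the ball to travel faster than the waves. In this article the long-time behaviour of all finite energy solutions in three dimensions is studied under a Wiener condition on the charge density. No smallness, symmetry or spatial decay is required of the data. We show that the velocity converges to a limit strictly below the wave speed, that the spin becomes parallel or perpendicular to this limit, and that the field splits in the energy norm into a soliton field and a free wave. We also show that finitely many spinning charges in a confining potential come to rest if no subcollection of them is neutral. The proof starts from the Cherenkov criterion, which forces the mean speed below the wave speed. The remaining nonradiating motions are classified by moving the smearing of the charge from space to time.
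\end{abstract}

\maketitle

\section{Introduction}

A charge that outruns the waves of the surrounding medium radiates even if it does not accelerate. Kujanp\"a\"a \cite{Kuj} expressed this microlocally. A source carried by a world line $K$ emits propagating singularities where the conormal bundle $N^*K$ meets the light cone, and this happens when the source is superluminal. He prescribed the source and used its radiation to recover the metric of the medium.

In this article the same mechanism is applied to a dynamical problem. The medium is known, and the motion of the source is not. We consider the model of the electron introduced by Abraham in 1903 \cite{Abr}, in which a rigid charge distribution is accelerated and turned by the field it generates. Energy is finite, so the charge cannot radiate at a positive rate forever, and one expects every solution to approach a soliton. This is known when the rotation is suppressed and the speed is bounded away from the wave speed, and there are results for a spinning charge whose centre stays at rest. To our knowledge the problem has remained open for a charge that both moves and spins.

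There are two obstacles. First, the speed may exceed the wave speed, so that the retarded time is multivalued. Second, translation and rotation couple to the field through different form factors, and their radiation may interfere destructively. The classical proofs divide by the form factor, which is no longer possible.

The Cherenkov criterion removes the first obstacle. Seen from far away, a typical limit motion is a point charge on a straight line, and the spin is invisible. If the line is spacelike, its characteristic conormals produce radiation. The borderline case of a null line is excluded by an energy estimate. For the second obstacle we use that, on the light cone, smearing a source in space is equivalent to smearing it in time. After this exchange the source lies on a two-dimensional sheet, and unique continuation goes around it. Gauss's law then separates the charge from the spin.

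The rest of this section contains the model, the results, earlier work and an example. Section \ref{sec:pre} sets up the notation. Section \ref{sec:rad} analyses nonradiating motions, and Section \ref{sec:proof} proves the theorems. Routine computations are collected in Appendix \ref{app}.

\subsection{The Model}

The wave speed is normalised to $1$. Let $\rho\in C_c^\infty(\R^3)$ be real, radial and supported in $\{|x|\le R\}$. Let $m>0$ be the mass and $I>0$ the moment of inertia. The unknowns are the field $F=(E,B)$, the position $q$ and the angular velocity $\Omega$. They satisfy
\begin{equation}\label{model}
\begin{split}
&\partial_tE=\curl B-j,\quad \partial_tB=-\curl E,\quad \dive E=\rho(x-q),\quad \dive B=0,\\
&j=\big(\dot q+\Omega\times(x-q)\big)\rho(x-q),\\
&m\ddot q=\int\big(\rho(x-q)E+j\times B\big)dx,\qquad
I\dot\Omega=\int(x-q)\times\big(\rho(x-q)E+j\times B\big)dx .
\end{split}
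\end{equation}
A solution has finite energy if $F\in C(\R;L^2(\R^3;\R^6))$. The free Maxwell group is denoted by $U(t)$.

We write $\hat f(k)=\int e^{-ik\cdot x}f\,dx$, $\kappa=|k|$ and $n=k/|k|$, and we identify radial functions with their profiles. Put $\mu(x)=\int_{|x|}^\infty\rho(a)a\,da$. Then $\mu\in C_c^\infty(\R^3)$ and $\nabla\mu=-x\rho$, so
\[
j=\rho(x-q)\dot q+\curl\big(\mu(x-q)\Omega\big),\qquad \hat\rho'(\kappa)=-\kappa\hat\mu(\kappa).
\]
The Wiener condition for this model is
\begin{equation}\label{W}
\hat\mu(k)\ne0\quad\text{for all }k\neq0 .
\end{equation}
Since $\hat\rho(\kappa)=\int_\kappa^\infty a\hat\mu(a)\,da$, it implies the usual condition that $\hat\rho$ has no zeros. In particular the total charge $e=\hat\rho(0)$ is nonzero.

\begin{remark}
Examples are obtained from $\mu=\psi*\psi+\psi_1*\psi_1$ and $\rho=-\mu'/|x|$. Here $\psi\in C_c^\infty$ is real, radial and nonzero, and $\psi_1$ is a generic dilate of $\psi$. Condition \eqref{W} is unchanged when $\rho$ is multiplied by a nonzero constant, so it does not restrict the strength of the coupling.
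\end{remark}

Let $y=(v,\Omega)$ with $|v|<1$. The field $F_y=(E_y,B_y)\in L^2$ of a charge with constant velocity $v$ and constant angular velocity $\Omega$ is given by
\begin{equation}\label{Fy}
\hat E_y=i\,\frac{(k\cdot v)\hat\jmath_y-k\hat\rho}{d},\quad \hat B_y=\frac{ik\times\hat\jmath_y}{d},\qquad
\hat\jmath_y=\hat\rho v+i\hat\mu\,k\times\Omega,\quad d=\kappa^2-(k\cdot v)^2 .
\end{equation}
The travelling field $F_y(x-vt)$ yields a solution of \eqref{model}, called a soliton, exactly when $\Omega\times v=0$ or $\Omega\cdot v=0$. See \cite{Sch}, \cite[Chapter 10]{Spo} and Lemma \ref{lem:L} below.

\subsection{The Main Results}

\begin{theorem}\label{main}
Assume \eqref{W}. For every finite energy solution of \eqref{model} there are a velocity $v_+$ with $|v_+|<1$ and a divergence free $F_+\in L^2(\R^3;\R^6)$ such that the following hold as $t\to+\infty$.
\begin{enumerate}
\item[(i)] $\ddot q(t)\to0$, $\dot\Omega(t)\to0$, $\dot q(t)\to v_+$, and $|\Omega(t)|$ converges.
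\item[(ii)] $\Omega(t)\times v_+\to0$ or $\Omega(t)\cdot v_+\to0$.
\item[(iii)] $\big\|F(t)-F_{(v_+,\Omega(t))}(\,\cdot-q(t))-U(t)F_+\big\|_{L^2}\to0$.
\end{enumerate}
\end{theorem}

In particular, a charge with any initial speed is subluminal after a finite time. The corresponding statement for $t\to-\infty$ follows by time reversal.

\begin{remark}
If $v_+\ne0$ and the first alternative of (ii) holds, then $\Omega(t)$ converges. In the other cases $\Omega(t)$ approaches a circle or a sphere of solitons that are rotations of one another. We do not prove that it selects one of them, and we give no rates.
\end{remark}

\begin{remark}
The momentum $m\dot q$ may be replaced by $m\dot q(1-|\dot q|^2/c_0^2)^{-1/2}$ with any $c_0\ge1$. The case $c_0>1$ describes a relativistic charge in a dielectric. The proof is the same, with $\frac m2|v|^2$ in \eqref{L} replaced by the strictly convex function $-mc_0^2(1-|v|^2/c_0^2)^{1/2}$.
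\end{remark}

The method also applies to several charges. Consider $N$ particles with densities $e_i\rho(x-q_i)$, masses $m_i>0$ and moments of inertia $I_i>0$. The sources in Maxwell's equations are now the sums of the individual sources. Each particle obeys the last line of \eqref{model} with its own density and current, and with an additional force $-\nabla_{q_i}V$.

\begin{theorem}\label{many}
Assume that $\hat\rho$ has no zeros, that $V\in C^\infty(\R^{3N})$ tends to $+\infty$ at infinity, and that $\sum_{i\in J}e_i\ne0$ for every nonempty $J\subset\{1,\dots,N\}$. Then every finite energy solution satisfies $\dot q_i(t)\to0$ and $\ddot q_i(t)\to0$ as $t\to+\infty$, for all $i$.
\end{theorem}

Thus confined classical electrons have no persistent orbital motion, however their radiation interferes.

\subsection{Background and Previous Work}

The model and its history are presented in \cite{Spo}, and its conservation laws in \cite{Kie}. For surveys of global attraction in Hamiltonian field theories, see \cite{Kom,CKK}.

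The role of the Wiener condition was discovered by Komech, Spohn and Kunze \cite{KSK}, for a relativistic particle in a scalar field. Attraction to solitons in that model was proved in \cite{KS98}. The Maxwell field was treated by Komech and Spohn \cite{KS00} and by Imaikin, Komech and Mauser \cite{IKM}. These works concern one subluminal particle without spin. They assume spatial decay of the data and give convergence in local energy seminorms. Asymptotics in the global norm are known for small charge \cite[Chapter 5]{Spo} and near solitons \cite{IKS11}. The free wave cannot be omitted from such asymptotics; compare \cite{Ima}.

For a spinning charge whose centre stays at rest, see Appel and Kiessling \cite{AK}, Imaikin, Komech and Spohn \cite{IKS04}, and Kunze \cite{Kun}. For a moving and spinning charge, Komech and Kopylova studied the stability of solitons in three dimensions \cite{KK23} and global attraction in two dimensions \cite{KK24}. In two dimensions the spin is a scalar and does not precess.

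Superluminal motion of a confined particle in a scalar field was considered in \cite{KKS}. Fr\"ohlich and Gang \cite{FG} proved Cherenkov deceleration in a Bose gas, for small fields and a range of initial speeds; see also \cite{Leg}. For densities violating the Wiener condition, nonradiating accelerated motions have been known since Schott \cite{Scho}.

Several ideas below are borrowed. The criterion $N^*K\cap\{\text{light cone}\}\neq\emptyset$ is used in the form given in \cite{Kuj}, although we do not need the parametrix constructed there. The strategy of passing to limit trajectories and then classifying the nonradiating ones is that of \cite{KK07}. The description of nonradiating currents by their Fourier transform on the light cone is in \cite{DW}. Lemma \ref{lem:rellich} is a version of the classical results of Rellich and Friedlander \cite{Fri}.

\subsection{Illustrative Example}\label{sec:example}

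Prescribe $q=vt$ and a constant $\Omega$, and write $u_\perp=u-(n\cdot u)n$. Up to a constant factor, the energy of the transverse field created by the current between the times $0$ and $T$ is
\[
\int|\hat\jmath_{y,\perp}(k)|^2\,\frac{\sin^2\big((\kappa-k\cdot v)T/2\big)}{(\kappa-k\cdot v)^2}\,dk .
\]
The conormals of the world line are the covectors $(k,-k\cdot v)$, so the denominator vanishes exactly at the characteristic conormals. For $|v|<1$ there are none, and the energy is bounded in $T$. For $|v|>1$ they form the Cherenkov cone, and the energy grows linearly. For $|v|=1$ the cone degenerates to a ray, but the energy is still unbounded. Proposition \ref{prop:cher} extends these conclusions from uniform motions to the mean velocities of arbitrary motions.

\section{Preliminaries}\label{sec:pre}

\subsection{Conserved Quantities}

Write $v=\dot q$ and $y=(v,\Omega)$. Define
\[
H=\frac m2|v|^2+\frac I2|\Omega|^2+\frac12\|F\|_{L^2}^2,\qquad P=mv+\int E\times B\,dx,\qquad M=I\Omega+\int\mu(x-q)B\,dx .
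\]
The next two lemmas are essentially known. They are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:cons}
Finite energy data satisfying the two divergence constraints give a unique global solution. The quantities $H$ and $P$ are conserved, and $\dot M=\Omega\times M$. Hence $|M|$ is conserved. The functions $y,\dot y,\ddot y$ are bounded on $\R$.
\end{lemma}

\begin{lemma}\label{lem:L}
On $\{|v|<1\}\times\R^3$ the function
\begin{equation}\label{L}
\mathcal L(y)=\frac m2|v|^2+\frac I2|\Omega|^2+\frac1{2(2\pi)^3}\int\frac{\hat\rho^2|v_\perp|^2+\hat\mu^2|k\times\Omega|^2}{\kappa^2-(k\cdot v)^2}\,dk
\end{equation}
is strictly convex. Its gradient is $(\mathbf P(y),\mathbf M(y))$, where $\mathbf P(y)$ and $\mathbf M(y)$ are the values of $P$ and $M$ for the field $F_y(\,\cdot-q)$. Moreover, $\Omega\times\mathbf M(y)=0$ if and only if $\Omega\times v=0$ or $\Omega\cdot v=0$.
\end{lemma}

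\subsection{The Radiated Field}

The amplitude $\alpha=\hat E_\perp-n\times\hat B$ satisfies
\begin{equation}\label{alpha}
\dot\alpha=-i\kappa\alpha-\hat\jmath_\perp,\qquad \int|\alpha|^2dk=(2\pi)^3\|(E_\perp,B)\|_{L^2}^2 .
\end{equation}
The amplitude of $F_y$ is $\alpha_y=i\hat\jmath_{y,\perp}/(\kappa-k\cdot v)$.

By a \emph{motion} we mean any $y=(v,\Omega)\in C^1(\R;\R^6)$. It need not solve \eqref{model}. For a motion we put
\[
Q(s)=\int_0^sv,\qquad \sigma_n(s)=s-n\cdot Q(s),\qquad \hat\jmath(s,k)=e^{-ik\cdot Q(s)}\hat\jmath_{y(s)}(k),
\]
\[
\mathcal R(t_1,t_2;k)=\int_{t_1}^{t_2}e^{i\kappa s}\hat\jmath_\perp(s,k)\,ds .
\]
For a solution with $q(0)=0$, equation \eqref{alpha} gives $\mathcal R=e^{i\kappa t_1}\alpha(t_1)-e^{i\kappa t_2}\alpha(t_2)$. So $\mathcal R$ is bounded in $L^2$, uniformly in $t_1$ and $t_2$.

Let $r(\sigma)$ and $w(\sigma)$ be the integrals of $\rho$ and $\mu$ over the plane $x_1=\sigma$. They are smooth, even and supported in $[-R,R]$. Their Fourier transforms are $\hat\rho(\kappa)$ and $\hat\mu(\kappa)$. Define
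\begin{equation}\label{A}
A_n(\sigma;t_1,t_2)=\int_{t_1}^{t_2}\Big(r\big(\sigma-\sigma_n(s)\big)v_\perp(s)-w'\big(\sigma-\sigma_n(s)\big)\,n\times\Omega(s)\Big)ds .
\end{equation}
Then $\mathcal R(t_1,t_2;\kappa n)=\int e^{i\kappa\sigma}A_n(\sigma;t_1,t_2)\,d\sigma$, and Plancherel's theorem gives
\begin{equation}\label{planch}
\|\mathcal R(t_1,t_2)\|_{L^2}^2=\pi\int_{\Sp}\int_\R|\partial_\sigma A_n(\sigma;t_1,t_2)|^2\,d\sigma\,dn .
\end{equation}
If $|\sigma_n(s)|\to\infty$ as $|s|\to\infty$, we write $A_n(\sigma)$ for the integral \eqref{A} over all $s\in\R$. It is the transverse part of the integral of the current over the null hyperplane $t-n\cdot x=\sigma$.

\subsection{A Compact Family of Motions}

\begin{definition}
Fix $C_0>0$. The set $\K$ consists of the motions such that $|y|\le C_0$ and $|\dot y|\le C_0$, the derivative $\dot y$ is $C_0$-Lipschitz, and $\|\mathcal R(t_1,t_2)\|_{L^2}\le C_0$ for all $t_1,t_2$.
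\end{definition}

The motion of any given finite energy solution belongs to $\K$ when $C_0$ is large. By the Arzel\`a--Ascoli theorem and Fatou's lemma, $\K$ is compact in $C^1_{loc}$. The shifts $\Theta_ty=y(t+\cdot)$ define a continuous flow on $\K$, since they multiply $\mathcal R$ by a factor of modulus one. An invariant probability measure $\nu$ has the \emph{mean velocity} $\int v(0)\,d\nu$. Let $c$ be the largest length of a mean velocity. The maximum exists by weak compactness, and by the ergodic decomposition it is attained by an ergodic measure.

For every $\epsilon>0$ there is $C_\epsilon$ such that
\begin{equation}\label{mean}
|Q(t)-Q(s)|\le(c+\epsilon)|t-s|+C_\epsilon\qquad\text{for all }y\in\K,\ t,s\in\R .
\end{equation}
Otherwise there would be $y_l\in\K$ and $T_l\to\infty$ with $|Q_l(T_l)|\ge(c+\epsilon)T_l$. A weak limit of the measures $T_l^{-1}\int_0^{T_l}\delta_{\Theta_ty_l}\,dt$ would then be invariant, with a mean velocity of length at least $c+\epsilon$.

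\subsection{Two Classical Facts}

A tempered distribution on $\R$ whose Fourier transform is supported at the origin is a polynomial. In particular, let $f\in C_c^\infty(\R)$ and let $g$ be bounded and continuous with $f*g=0$. If $\hat f$ has no zeros, then $g=0$. If $\hat f$ vanishes only at the origin, then $g$ is constant.

We also use the global form of Holmgren's theorem, due to John (\cite{John}, \cite[Section 8.6]{Hor}). Let $\mathcal O\subset\R^3$ be an open neighbourhood of the segment from $x_0$ to $x_1$, and let $T>|x_1-x_0|$. Suppose that a distribution $u$ satisfies $\Box u=0$ in $(t_0-T,t_0+T)\times\mathcal O$, where $\Box=\partial_t^2-\Delta$. If $u$ vanishes in the product of this time interval with a neighbourhood of $x_1$, then $u$ vanishes near $(t_0,x_0)$.

\section{Nonradiating Motions}\label{sec:rad}

Nothing in this section uses the force and torque equations. There are two objectives, Propositions \ref{prop:cher} and \ref{prop:rigid}. The first is the Cherenkov criterion for mean velocities.

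\begin{proposition}\label{prop:cher}
If $e\ne0$, then $c<1$.
\end{proposition}

Its proof requires a definition and three lemmas.

\begin{definition}
An open set $\Gamma\subset\Sp$ is \emph{free} for $y\in\K$ if it contains no limit point of $Q(s)/s$ as $s\to\pm\infty$. Let $\mathcal D_\Gamma$ be the space of smooth $\mathbb C^3$-valued functions with compact support in $\{k\neq0:n\in\Gamma\}$. For free $\Gamma$ and $a\in\mathcal D_\Gamma$ put
\[
N_a(y)=\int_\R\Big(\int a(k)\cdot\hat\jmath_\perp(s,k)\,e^{i\kappa s}\,dk\Big)ds .
\]
The motion is \emph{nonradiating in} $\Gamma$ if $N_a(y)=0$ for all $a\in\mathcal D_\Gamma$.
\end{definition}

The phase $\kappa s-k\cdot Q(s)$ has $k$-gradient $sn-Q(s)$. On the support of $a$ this has length comparable to $|s|$ when $|s|$ is large. Two integrations by parts show that the inner integral is $O(s^{-2})$, so $N_a(y)$ is well defined.

\begin{lemma}\label{lem:shift}
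If $\Gamma$ is free for $y\in\K$ and $a\in\mathcal D_\Gamma$, then $|N_a(y)|\le C_0\|a\|_{L^2}$, and $N_a(\Theta_ty)\to0$ as $t\to+\infty$.
\end{lemma}

\begin{proof}
The bound follows from $N_a(y)=\lim_{T\to\infty}\int a\cdot\mathcal R(-T,T)\,dk$. Hence $N_a(y)=\int a\cdot\mathcal R_\infty\,dk$ for some $\mathcal R_\infty\in L^2$. The set $\Gamma$ is also free for $\Theta_ty$, and a change of variables gives $N_a(\Theta_ty)=N_{a_t}(y)$ with $a_t=ae^{-i(\kappa t-k\cdot Q(t))}$. The functions $a_t$ are bounded in $L^2$. By the integration by parts above, they tend to zero weakly.
\end{proof}

\begin{lemma}\label{lem:const}
Let $y\in\K$ be nonradiating in $\Gamma$. Suppose that $\sigma_n(s)/s$ is bounded below by a positive constant for large $|s|$, locally uniformly in $n\in\Gamma$. Then $A_n(\sigma)$ is independent of $\sigma$ for every $n\in\Gamma$.
\end{lemma}

\begin{proof}
The times $s$ with $|\sigma_n(s)|\le T+R$ lie in an interval of length $O(T)$ for $T\ge1$. So $A_n(\sigma)$ is continuous in $(n,\sigma)$, and $\int_{-T}^T|A_n|\,d\sigma=O(T)$ locally uniformly in $n$.

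Take $a(\kappa n)=\kappa^{-2}f(\kappa)g(n)$ with $f\in C_c^\infty(0,\infty)$ and $g\in C_c^\infty(\Gamma;\mathbb C^3)$. Put $\check f(\sigma)=\int f(\kappa)e^{i\kappa\sigma}d\kappa$. By Fubini's theorem,
\[
0=N_a(y)=\int_\Gamma g(n)\cdot\int_\R A_n(\sigma)\check f(\sigma)\,d\sigma\,dn .
\]
The inner integral is continuous in $n$, so it vanishes for every $n$. As $A_n$ is real, its Fourier transform is supported at the origin. Thus $A_n$ is a polynomial, and the growth bound makes it constant.
\end{proof}

\begin{lemma}\label{lem:tube}
Let $e\ne0$, and let $y\in\K$ be nonradiating in $\Gamma$. Assume one of the following:
\begin{enumerate}
\item[(a)] $c<1$ and $\Gamma=\Sp$;
\item[(b)] $c=1$, $Q(s)/s\to\bv\in\Sp$ as $s\to\pm\infty$, and $\Gamma=\Sp\setminus\{\bv\}$.
\end{enumerate}
Then there is a vector $\bv$, which is the given one in case (b) and satisfies $|\bv|\le c$, such that $Q(s)-\bv s$ is bounded and
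\begin{equation}\label{Cn}
A_n\equiv C_n:=\frac{e\,\bv_\perp}{1-n\cdot\bv},\qquad n\in\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the asymptotic velocity.} Lemma \ref{lem:const} applies in both cases. Call the constant value $C_n$. Let $\lambda_l\to\infty$ be any sequence for which $Q(\lambda_ls)/\lambda_l$ converges locally uniformly, and let $Y(s)$ be the limit. Then $v(\lambda_l\,\cdot)\to Y'$ weakly-$*$ in $L^\infty$. In case (a), $Y$ is $c$-Lipschitz by \eqref{mean}. In case (b), $Y(s)=\bv s$.

Integrate $A_n=C_n$ against $\lambda_l^{-1}\chi(\sigma/\lambda_l)$, where $\chi\in C_c^\infty(\R)$. Since $\int r=e$ and $\int w'=0$, the spin term disappears in the limit and we get
\[
e\int\chi(s-n\cdot Y)\,Y'_\perp\,ds=C_n\int\chi=C_n\int\chi(s-n\cdot Y)\,(1-n\cdot Y')\,ds .
\]
The map $s\mapsto s-n\cdot Y(s)$ is bi-Lipschitz. Therefore $eY'_\perp=C_n(1-n\cdot Y')$ almost everywhere. This proves \eqref{Cn} in case (b).

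In case (a) the last identity reads $n-Y'(s)=(1-n\cdot Y'(s))(n-C_n/e)$. So $Y'(s)$ lies on the line through $n$ with direction $n-C_n/e$. A line meets $\Sp$ at most twice, so the lines belonging to three distinct $n$ have at most one common point. Hence $Y'$ is almost everywhere equal to a vector $\bv$ that does not depend on the sequence $\lambda_l$. It follows that $Q(s)/s\to\bv$ as $s\to\pm\infty$, and \eqref{Cn} holds.

\emph{Step 2: an integrated identity.} Put $\xi(s)=Q(s)-\bv s$, so that $\xi(s)=o(|s|)$. Define the linear map
\[
\Pi_nu=u_\perp+(n\cdot u)C_n/e .
\]
Its kernel is $\R(n-\bv)$, and $Q_\perp=\Pi_n\xi+\sigma_nC_n/e$. Substitute this into \eqref{A}, use $\int r(\sigma-\sigma_n)\dot\sigma_n\,ds=e$, and integrate by parts in $s$. The result is that $A_n-C_n$ is the derivative of
\[
B_n(\sigma)=\int_\R\Big(r(\sigma-\sigma_n)\,\dot\sigma_n\,\Pi_n\xi-w(\sigma-\sigma_n)\,n\times\Omega\Big)ds .
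\]
Thus $B_n$ is constant.

\emph{Step 3: boundedness.} Suppose that $\xi$ is unbounded. Let $s_l$ maximise $|\xi(s)|-|s|/l$, and put $\lambda_l=|\xi(s_l)|$. Then $\lambda_l\to\infty$. The functions $X_l(s)=\xi(s_l+\lambda_ls)/\lambda_l$ are uniformly Lipschitz and satisfy
\[
|X_l(0)|=1,\qquad |X_l(s)|\le1+|s|/l .
\]
Pass to a locally uniform limit $X$. By \eqref{mean} and $c\le1$, the curve $\bv s+X(s)$ is $1$-Lipschitz.

Fix $n\in\Gamma$ and put $\tau_l(s)=(1-n\cdot\bv)s-n\cdot X_l(s)$. Then
\[
\sigma_n(s_l+\lambda_ls)=p_l+\lambda_l\tau_l(s),\qquad p_l=(1-n\cdot\bv)s_l .
\]
The limit $\tau$ of $\tau_l$ is Lipschitz, nondecreasing and onto $\R$. Integrate the constant $B_n$ against $\lambda_l^{-2}\chi((\sigma-p_l)/\lambda_l)$. Only a fixed bounded range of the rescaled variable $s$ contributes when $l$ is large. The constant and the spin term each contribute $O(1/\lambda_l)$, and so
\[
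e\int\chi(\tau_l)\,\tau_l'\,\Pi_nX_l\,ds=O(1/\lambda_l).
\]
Since $\tau_l'\to\tau'$ weakly-$*$, we obtain $\int\chi(\tau)\tau'\,\Pi_nX\,ds=0$ for every $\chi$. Almost every level set of $\tau$ is a single point, and a change of variables shows that $\Pi_nX$ vanishes at that point.

By continuity, $\Pi_nX(0)=0$ unless $\tau$ is constant near $0$. In that exceptional case $\bv+X'=n$ almost everywhere near $0$, which is possible for at most one $n$. So $X(0)\in\R(n-\bv)$ for all but at most one $n\in\Gamma$. This forces $X(0)=0$ and contradicts $|X(0)|=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cher}]
Suppose that $c\ge1$. Let $\nu$ be an ergodic measure whose mean velocity $\bv$ has length $c$. By Birkhoff's theorem, the invariant set on which $Q(s)/s\to\bv$ as $s\to\pm\infty$ has full measure. On this set $\Gamma=\Sp\setminus\{\bv\}$ is free.

For $a\in\mathcal D_\Gamma$, the function $N_a\circ\Theta_t$ has the same distribution as $N_a$. By Lemma \ref{lem:shift} it tends to zero pointwise. Hence $N_a=0$ almost everywhere. Using a countable $L^2$-dense family of functions $a$ and the bound in Lemma \ref{lem:shift}, we find a motion $y\in\K$ that has asymptotic velocity $\bv$ and is nonradiating in $\Gamma$.

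\emph{The case $c>1$.} Here $\Gamma=\Sp$. Use the test function $\epsilon^{-2}a(k/\epsilon)$ and rescale $k$ and $s$. With $Q_\epsilon(s)=\epsilon Q(s/\epsilon)$ this gives
\[
0=\int_\R\int a(k)\cdot\Big(\hat\rho(\epsilon k)v_\perp(s/\epsilon)+i\epsilon\hat\mu(\epsilon k)\,k\times\Omega(s/\epsilon)\Big)e^{i(\kappa s-k\cdot Q_\epsilon(s))}\,dk\,ds .
\]
For small $\epsilon$ and $|s|\ge1$ we have $|sn-Q_\epsilon(s)|\ge(c-1)|s|/2$. So the inner integral is bounded by $C(1+s^2)^{-1}$, uniformly in $\epsilon$. As $\epsilon\to0$, we have $Q_\epsilon(s)\to\bv s$ locally uniformly and $v(\cdot/\epsilon)\to\bv$ weakly-$*$. Therefore
\[
0=e\int_\R\int a\cdot\bv_\perp\,e^{i(\kappa-k\cdot\bv)s}\,dk\,ds=2\pi e\int a\cdot\bv_\perp\,\delta(\kappa-k\cdot\bv)\,dk .
\]
The last integral is taken over the characteristic conormals of the line $x=\bv t$. They form a nonempty smooth cone, on which $|\bv_\perp|^2=c^2-1>0$. The choice $a=\chi\bv_\perp$, with a cutoff $\chi\ge0$ that is nonzero somewhere on the cone, gives a contradiction.

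\emph{The case $c=1$.} By Lemma \ref{lem:tube}, $|Q(s)-\bv s|\le b$ for some $b$, and \eqref{Cn} holds. In particular $|\sigma_n(s)-(1-n\cdot\bv)s|\le b$. Hence $A_n(-b-R;0,T)=0$. If $(1-n\cdot\bv)T\ge2(b+R)$, then all times contributing to $A_n(b+R)$ lie in $[0,T]$, so $A_n(b+R;0,T)=C_n$. For such $n$ the Cauchy--Schwarz inequality gives
\[
\int|\partial_\sigma A_n(\sigma;0,T)|^2d\sigma\ge\frac{|C_n|^2}{2(b+R)} .
\]
Letting $T\to\infty$ in \eqref{planch}, we get $\int_{\Sp}|C_n|^2dn<\infty$. But $|C_n|=|e|\cot(\theta/2)$, where $\theta$ is the angle between $n$ and $\bv$. This function is not square integrable on $\Sp$.
\end{proof}

We turn to the second objective, which is to separate the charge from the spin. It is stated for several charges, and the initial positions $Q_i(0)$ are arbitrary.

\begin{proposition}\label{prop:rigid}
Assume that $\hat\rho$ has no zeros, and let $|\bv|<1$. Let $y_1,\dots,y_N$ be bounded motions with trajectories $Q_i$ such that each $Q_i(s)-\bv s$ is bounded. Let $A^i_n$ be the corresponding functions \eqref{A}, integrated over $\R$. If $\sum_ie_iA_n^i$ is constant in $\sigma$ for every $n\in\Sp$, then the measure
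\[
\sum_ie_i\,\delta_{Q_i(t)-\bv t}
\]
is independent of $t$.
\end{proposition}

The proof uses the following lemma, proved in Appendix \ref{app}. We write $G$ for the retarded fundamental solution of $\Box$, and $D=\partial_t+\bv\cdot\nabla$.

\begin{lemma}\label{lem:rellich}
Let $|\bv|<1$, and let $S\in\mathcal D'(\R^4)$ be supported in a tube $\{|x-\bv t|\le b_0\}$. Suppose that $S*\psi$ is bounded for every $\psi\in C_c^\infty(\R^4)$, and that the push-forward of $S$ by $(t,x)\mapsto t-n\cdot x$ vanishes for every $n\in\Sp$. Then $D(G*S)=0$ outside some tube $\{|x-\bv t|\le b\}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
\emph{Step 1: smearing in time.} Define the auxiliary sources
\begin{align*}
\varrho(t,x)&=\sum_ie_i\int r(t-s)\,\delta(x-Q_i(s))\,ds,\\
J(t,x)&=\sum_ie_i\int\Big(r(t-s)\,v_i(s)\,\delta(x-Q_i(s))+w(t-s)\curl\big(\Omega_i(s)\delta(x-Q_i(s))\big)\Big)ds .
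\end{align*}
They satisfy $\partial_t\varrho+\dive J=0$. They are supported on the sheet
\[
\Sigma_R=\{(t,Q_i(s)):|t-s|\le R,\ 1\le i\le N\}.
\]
Put $S=-\nabla\varrho-\partial_tJ$ and $\mathcal E=G*S$. This is the retarded electric field of $(\varrho,J)$, and
\[
\dive\mathcal E=G*(-\Delta\varrho+\partial_t^2\varrho)=\varrho .
\]

Denote the push-forward by $t-n\cdot x$ with a star. It turns $\partial_t$ into $\partial_\sigma$ and $\nabla$ into $-n\partial_\sigma$. Comparison with \eqref{A} gives $(J_*)_\perp=\sum_ie_iA_n^i$, so the auxiliary current has the same radiation as the true one. The continuity equation gives $\partial_\sigma\varrho_*=n\cdot\partial_\sigma J_*$. Hence
\[
S_*=n\,\partial_\sigma\varrho_*-\partial_\sigma J_*=-\partial_\sigma(J_*)_\perp=0 .
\]
By Lemma \ref{lem:rellich}, $D\mathcal E=0$ outside a tube $\{|x-\bv t|\le b\}$.

\emph{Step 2: local integrability.} We have
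\[
G*\varrho=\sum_ie_i\int\frac{r(t-s-|x-Q_i(s)|)}{4\pi|x-Q_i(s)|}\,ds,
\]
and there are similar formulas for the two parts of $G*J$. For $(t,x)$ in a compact set, only a bounded interval of $s$ contributes, because $|\bv|<1$. Time derivatives fall on $r$ and $w$. Each term of $\mathcal E=-\nabla(G*\varrho)-\partial_t(G*J)$ contains at most one space derivative, including the term due to the spin. So on compact sets $|\mathcal E|\le C\sum_i\int|x-Q_i(s)|^{-2}ds$, with the integral over a bounded interval. Thus $\mathcal E\in L^1_{loc}(\R^4)$. The same formulas show that $\mathcal E$ is smooth outside $\Sigma_R$.

\emph{Step 3: continuation around the sheet.} Choose $\ell$ with $\ell-|\bv|(\ell+1)>2b+1$, and put $R'=R+\ell+1$. Let $(t_0,x_0)$ be a point of the tube that does not lie on $\Sigma_{R'}$. Then $x_0$ is not on the compact set
\[
\gamma=\bigcup_iQ_i\big([t_0-R',t_0+R']\big).
\]
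The radial projection of $\gamma$ from $x_0$ is a finite union of Lipschitz curves on the sphere. So some ray from $x_0$ misses $\gamma$. Let $x_1$ be the point at distance $\ell$ on this ray, and let $\mathcal O$ be a neighbourhood of the segment from $x_0$ to $x_1$ that misses $\gamma$.

The set $\{|t-t_0|<\ell+1\}\times\mathcal O$ is disjoint from $\Sigma_R$, so $\Box D\mathcal E=0$ there. For the same times, the unit ball around $x_1$ is outside the tube, by the choice of $\ell$. The Holmgren--John theorem shows that $D\mathcal E=0$ near $(t_0,x_0)$. We conclude that $D\mathcal E=0$ on $\R^4\setminus\Sigma_{R'}$.

\emph{Step 4: Gauss's law.} The lines with direction $(1,\bv)$ that meet $\Sigma_{R'}$ fill a finite union of $C^1$ images of subsets of $\R^3$. This is a null set in $\R^4$. Along every other such line $\mathcal E$ is smooth and constant. Hence, for each $h\in\R$,
\[
\mathcal E(t+h,x+\bv h)=\mathcal E(t,x)\quad\text{almost everywhere}.
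\]
By Step 2 this is an identity of distributions. Its divergence shows that $\varrho$ has the same invariance, and $\varrho$ does not involve the spins. Testing in $x$ against $f\in C_c^\infty(\R^3)$, we get $r*g=0$ for the bounded function
\[
g(s)=\sum_ie_i\big(f(Q_i(s+h)-\bv h)-f(Q_i(s))\big).
\]
Since $\hat r=\hat\rho$ has no zeros, $g=0$. Taking $s=0$ proves the claim.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{many}}\label{sec:proof}

Theorem \ref{main} is obtained in three stages. We first show that the accelerations vanish asymptotically, then split off the free wave, and finally identify the limit by means of the conservation laws. Fix a finite energy solution, normalised by $q(0)=0$, and choose $C_0$ so that its motion $y$ belongs to $\K$.

\begin{lemma}\label{lem:relax}
We have $\dot y(t)\to0$ as $t\to+\infty$, and $\limsup_{t\to+\infty}|v(t)|\le c<1$.
\end{lemma}

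\begin{proof}
By Proposition \ref{prop:cher} and \eqref{mean}, the whole sphere is free for every motion in $\K$. The $O(s^{-2})$ bound in the definition of $N_a$ is uniform on $\K$, so $N_a$ is continuous on $\K$.

Let $y^*=(v^*,\Omega^*)$ be a limit of $\Theta_{t_l}y$ with $t_l\to+\infty$. By Lemma \ref{lem:shift} it is nonradiating in $\Sp$. Lemma \ref{lem:tube}(a) and Proposition \ref{prop:rigid} with $N=1$ show that $v^*$ is a constant $\bv$, with $|\bv|\le c$.

The first term of \eqref{A} is then constant in $\sigma$, and so the second is constant too. This means that $w''*g=0$ for the bounded function $g(\sigma)=n\times\Omega^*(\sigma/(1-n\cdot\bv))$. By \eqref{W}, $g$ is constant. Since $n$ is arbitrary, $\Omega^*$ is constant.

Thus all limits are constant motions of speed at most $c$. The lemma follows from the compactness of $\K$ in $C^1_{loc}$.
\end{proof}

\begin{proposition}\label{prop:scat}
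There is a divergence free $F_+\in L^2$ such that
\[
\big\|F(t)-F_{y(t)}(\,\cdot-q(t))-U(t)F_+\big\|_{L^2}\to0\quad\text{as }t\to+\infty .
\]
\end{proposition}

\begin{proof}
Choose $t_0$ and $v_1<1$ such that $|v(t)|\le v_1$ for $t\ge t_0$. The fields $F(t)$ and $F_{y(t)}(\,\cdot-q(t))$ have the same divergence. By \eqref{alpha} it is therefore enough to prove that
\[
\beta(t)=e^{i\kappa t}\big(\alpha(t)-e^{-ik\cdot q(t)}\alpha_{y(t)}\big)
\]
converges in $L^2$. This function is bounded in $L^2$ for $t\ge t_0$. From \eqref{alpha} and the formula for $\alpha_y$,
\[
\dot\beta(t)=-e^{i\kappa\sigma_n(t)}\frac{d}{dt}\alpha_{y(t)}=-\frac i\kappa\int e^{i\kappa\sigma}h_t\big(\sigma-\sigma_n(t),n\big)\,d\sigma,
\]
where
\[
h_t(\sigma,n)=\frac d{dt}\,\frac{r(\sigma)v_\perp-w'(\sigma)\,n\times\Omega}{1-n\cdot v}.
\]
The function $h_t$ is real, supported in $|\sigma|\le R$, and bounded by $C|\dot y(t)|$. Plancherel's theorem gives
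\[
\re\langle\dot\beta(s),\dot\beta(s')\rangle_{L^2}=\pi\int_{\Sp}\int_\R h_s\big(\sigma-\sigma_n(s),n\big)\cdot h_{s'}\big(\sigma-\sigma_n(s'),n\big)\,d\sigma\,dn .
\]
This is bounded by $C|\dot y(s)||\dot y(s')|$. It vanishes if $|s-s'|>2R/(1-v_1)$, because $\dot\sigma_n\ge1-v_1$.

Put $f(t)=\|\beta(t)-\beta(t_0)\|^2$. For $t'>t>t_0$, the real inner product of $\beta(t)-\beta(t_0)$ and $\beta(t')-\beta(t)$ involves only times within a fixed distance of $t$. By Lemma \ref{lem:relax},
\[
f(t')=f(t)+\|\beta(t')-\beta(t)\|^2+o(1)\quad\text{as }t\to+\infty,\ \text{uniformly in }t'>t .
\]
Hence $\liminf f\ge\limsup f$, and the bounded function $f$ converges. The same identity then shows that $\beta(t)$ is Cauchy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The translated free wave $(U(t)F_+)(\,\cdot+q(t))$ tends weakly to zero in $L^2$. This follows from nonstationary phase, since $|q(t)|\le v_1t+C$. For $t\ge t_0$ the fields $F_{y(t)}$ stay in a compact subset of $L^2$, and a free wave has constant momentum. Proposition \ref{prop:scat} therefore gives, with $F_+=(E_+,B_+)$,
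\begin{equation}\label{PM}
\mathbf P(y(t))\to P_+:=P-\int E_+\times B_+\,dx,\qquad M(t)-\mathbf M(y(t))\to0 .
\end{equation}

Let $\Lambda$ be the set of limit points of $y(t)$ as $t\to+\infty$. It is compact and connected. On $\Lambda$ we have $\mathbf P=P_+$ and $|\mathbf M|=|M(0)|$. Suppose that $y(t_l)\to y^*\in\Lambda$. By Lemma \ref{lem:relax} and \eqref{PM}, $y(t)\to y^*$ and $M(t)\to\mathbf M(y^*)$ uniformly on $[t_l,t_l+1]$. Integrating $\dot M=\Omega\times M$ over this interval gives $\Omega^*\times\mathbf M(y^*)=0$. By Lemma \ref{lem:L}, every point of $\Lambda$ is a soliton.

It remains to show that $v$ and $|\Omega|$ are constant on $\Lambda$. The map $(\mathbf P,\mathbf M)=\nabla\mathcal L$ is injective by strict convexity. It commutes with the symmetries $(v,\Omega)\mapsto(Ov,\pm O\Omega)$, $O\in O(3)$, of $\mathcal L$. In particular it commutes with $v\mapsto-v$, so $\mathbf P(y)=0$ if and only if $v=0$. If $P_+=0$, then $v=0$ on $\Lambda$. In that case $\mathbf M$ is a fixed positive multiple of $\Omega$, and the claim follows.

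Let $P_+\ne0$. At a soliton with $v\ne0$, the vector $\mathbf P$ is fixed by every symmetry that fixes $y$, so it is parallel to $v$. The vector $\mathbf M$ is a multiple of $\Omega$. Hence, on $\Lambda$, the vector $\mathbf M$ has fixed length and is either parallel or perpendicular to $P_+$. Take two points of $\Lambda$ of the same type. Their vectors $\mathbf M$ are related by a symmetry whose matrix $O$ fixes $P_+$. By injectivity the two points are related by the same symmetry, so they have the same $v$ and the same $|\Omega|$. Thus $(v,|\Omega|)$ takes at most two values on $\Lambda$, and by connectedness it takes only one.

This proves (i). If $v_+\ne0$ and $\lim|\Omega|\ne0$, then the two types form disjoint closed sets, and connectedness gives (ii). Otherwise (ii) is trivial. Finally, (iii) follows from Proposition \ref{prop:scat} and the continuity of $y\mapsto F_y$ in $L^2$.
\end{proof}

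\begin{proof}[Proof of Theorem \ref{many}]
The proof of Lemma \ref{lem:cons} shows that the total energy, including $V$, is conserved. So the positions $q_i$, the field and $y_i,\dot y_i,\ddot y_i$ are bounded. Define $\mathcal R$ and $N_a$ using the total current. By \eqref{alpha}, $\mathcal R$ is bounded in $L^2$. Since the orbits are bounded, $N_a$ is defined for all $a\in\mathcal D_{\Sp}$, and the convergence of its time integral is uniform under time shifts.

Let $(Q_i,y_i^*)$ be a $C^1_{loc}$ limit of $(q_i,y_i)(t_l+\cdot)$ with $t_l\to+\infty$. Here we shift only in time. The proof of Lemma \ref{lem:shift}, with $a_t=ae^{-i\kappa t}$, shows that the limit is nonradiating. The proof of Lemma \ref{lem:const} then shows that $\sum_ie_iA^i_n$ is constant for every $n$.

By Proposition \ref{prop:rigid} with $\bv=0$, the measure $\sum_ie_i\delta_{Q_i(t)}$ is independent of $t$. No subcollection is neutral, so every $Q_i(t)$ belongs to the support of this measure. The support is a finite set, and hence each $Q_i$ is constant. The theorem follows by compactness.
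\end{proof}

\appendix
\section{Deferred Proofs}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:cons}]
On $L^2\times\R^9$, the evolution equations in \eqref{model} are a locally Lipschitz perturbation of the unitary Maxwell group. So they are locally well posed. The constraints are preserved because $\partial_t\rho(x-q)+\dive j=0$.

Let $f=\rho(x-q)E+j\times B$. In Fourier variables one checks that the field energy has derivative $-\int j\cdot E\,dx$, and that $\int E\times B\,dx$ has derivative $-\int f\,dx$. The kinetic energy has derivative
\[
\int\big(v+\Omega\times(x-q)\big)\cdot f\,dx=\int j\cdot E\,dx .
\]
Thus $H$ and $P$ are conserved. The solution is global, and $F$, $y$ and $\dot y$ are bounded. To bound $\ddot y$, differentiate the force and the torque, insert Maxwell's equations, and move the curls onto the smooth factors.

Put $z=x-q$. From $z\rho=-\nabla\mu$ we get $\int\rho\,z\times u\,dx=\int\mu\curl u\,dx$ for any field $u$. Using $\dive B=0$, we obtain
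\[
\int\rho\,z\times(E+v\times B)\,dx=-\int\mu\,(\partial_t+v\cdot\nabla)B\,dx=-\frac d{dt}\int\mu B\,dx .
\]
The remaining part of the torque is
\[
\int\rho\,z\times\big((\Omega\times z)\times B\big)dx=\Omega\times\int\rho\,(z\cdot B)\,z\,dx=\Omega\times\int\mu B\,dx .
\]
Adding the two parts gives $\dot M=\Omega\times M$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:L}]
The integrand in \eqref{L} equals $|\hat\jmath_{y,\perp}|^2/d$. The function $(u,d)\mapsto|u|^2/d$ is convex for $d>0$ and nonincreasing in $d$. Moreover $\hat\jmath_{y,\perp}$ is real linear in $y$, and $d$ is concave in $v$. So the integral is convex, and $\mathcal L$ is strictly convex.

Put $\hat{\mathcal A}=\hat\jmath_{y,\perp}/d$. Then \eqref{Fy} becomes $\hat B_y=ik\times\hat{\mathcal A}$ and $\hat E_y=i(k\cdot v)\hat{\mathcal A}-ik\hat\rho/\kappa^2$. By Plancherel's theorem,
\[
\int E_y\times B_y\,dx=\frac1{(2\pi)^3}\int\Big((k\cdot v)k\,|\hat{\mathcal A}|^2+\hat\rho\,\re\hat{\mathcal A}\Big)dk=\nabla_v\mathcal L-mv .
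\]
In the same way, $\int\mu B_y\,dx=\nabla_\Omega\mathcal L-I\Omega$. Explicitly,
\[
\mathbf M(y)=I\Omega+\gamma_0\int_{\Sp}\frac{\Omega-(n\cdot\Omega)n}{1-(n\cdot v)^2}\,dn,\qquad \gamma_0=\frac1{(2\pi)^3}\int_0^\infty\hat\mu^2\kappa^2\,d\kappa>0 .
\]
For $v=0$ this is a multiple of $\Omega$. Let $v\ne0$ point along the first axis. The linear map $\Omega\mapsto\mathbf M$ acts as a positive scalar on $\R v$ and as a positive scalar on $v^\perp$. The difference of the two scalars is
\[
\gamma_0\int_{\Sp}\frac{n_1^2-n_2^2}{1-|v|^2n_1^2}\,dn=\frac{\gamma_0}2\int_{\Sp}\frac{|v|^2(n_1^2-n_2^2)^2}{(1-|v|^2n_1^2)(1-|v|^2n_2^2)}\,dn>0 .
\]
So $\Omega\times\mathbf M(y)=0$ exactly when $\Omega$ lies in one of these two subspaces.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rellich}]
Convolve $S$ with a mollifier supported in the unit ball. This preserves the vanishing of the push-forwards, and it enlarges the tube by a bounded amount. So we may assume that $S$ is smooth with bounded derivatives. A Lorentz boost preserves $G$ and the family of null hyperplanes, so we may also assume that $\bv=0$. Let $S$ be supported in $|x|\le b_0$. For $|x|\ge 2b_0+1$ and $\hat x=x/|x|$, the function $u=G*S$ satisfies
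\[
u(t,x)=\int\frac{S(t-|x-z|,z)}{4\pi|x-z|}\,dz=\frac1{4\pi|x|}\int S(t-|x|+\hat x\cdot z,z)\,dz+O(|x|^{-2}),
\]
uniformly in $t$. The last integral vanishes by hypothesis, so $u=O(|x|^{-2})$. The derivatives of $S$ satisfy the same hypotheses, and so the derivatives of $u$ obey the same bound.

Let $Y$ be a spherical harmonic of degree $l$. Let $\chi$ be a Schwartz function with $\hat\chi\in C_c^\infty(\R\setminus\{0\})$. Define
\[
W(t,a)=a\int_{\Sp}(\chi*_tu)(t,a\theta)\,Y(\theta)\,d\theta,\qquad a\ge2b_0+1 .
\]
Then $(\partial_a^2-\partial_t^2)W=l(l+1)a^{-2}W$, and $W$, $\partial_tW$ and $\partial_aW$ are $O(1/a)$ uniformly in $t$. Integrating $(\partial_a\pm\partial_t)W$ along characteristics from $a=\infty$ gives
\[
\|\partial_tW(\cdot,a)\|_\infty\le l(l+1)\int_a^\infty\|W(\cdot,a')\|_\infty\,\frac{da'}{a'^2}.
\]
The time frequencies of $W$ lie in a compact set that avoids the origin. Hence $W=\chi_1*_t\partial_tW$ for a fixed $\chi_1\in L^1$, and $\|W(\cdot,a)\|_\infty\le C\|\partial_tW(\cdot,a)\|_\infty$. Gronwall's inequality now gives $W=0$.

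Since $Y$ and $\chi$ are arbitrary, the Fourier transform of $u(\cdot,x)$ is supported at the origin for $|x|\ge2b_0+1$. As $u$ is bounded, it is independent of $t$ there. The size of this region does not depend on the mollifier, which can therefore be removed.
\end{proof}

\begin{thebibliography}{IKS04}

\bibitem[Abr03]{Abr} M. Abraham, \emph{Prinzipien der Dynamik des Elektrons}, Ann. Phys. 10 (1903), 105--179.

\bibitem[AK02]{AK} W. Appel and M. Kiessling, \emph{Scattering and radiation damping in gyroscopic Lorentz electrodynamics}, Lett. Math. Phys. 60 (2002), 31--46.

\bibitem[CKK22]{CKK} A. Comech, A. Komech and E. Kopylova, \emph{Attractors of Hamiltonian nonlinear partial differential equations}, arXiv:2212.14152.

\bibitem[DW73]{DW} A. J. Devaney and E. Wolf, \emph{Radiating and nonradiating classical current distributions and the fields they generate}, Phys. Rev. D 8 (1973), 1044--1047.

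\bibitem[FG14]{FG} J. Fr\"ohlich and Z. Gang, \emph{Emission of Cherenkov radiation as a mechanism for Hamiltonian friction}, Adv. Math. 264 (2014); arXiv:1311.6377.

\bibitem[Fri73]{Fri} F. G. Friedlander, \emph{An inverse problem for radiation fields}, Proc. London Math. Soc. 27 (1973), 551--576.

\bibitem[H\"or90]{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem[IKM04]{IKM} V. Imaikin, A. Komech and N. Mauser, \emph{Soliton-type asymptotics for the coupled Maxwell--Lorentz equations}, Ann. Henri Poincar\'e 5 (2004), 1117--1135.

\bibitem[IKS04]{IKS04} V. Imaikin, A. Komech and H. Spohn, \emph{Rotating charge coupled to the Maxwell field: scattering theory and adiabatic limit}, Monatsh. Math. 142 (2004), 143--156.

\bibitem[IKS08]{IKS11} V. Imaykin, A. Komech and H. Spohn, \emph{On scattering of solitons for Maxwell equation coupled to a particle}, arXiv:0807.1972.

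\bibitem[Ima26]{Ima} V. Imaykin, \emph{On global attraction for a particle coupled to a scalar field}, arXiv:2605.23186.

\bibitem[Joh49]{John} F. John, \emph{On linear partial differential equations with analytic coefficients. Unique continuation of data}, Comm. Pure Appl. Math. 2 (1949), 209--253.

\bibitem[Kie99]{Kie} M. Kiessling, \emph{Classical electron theory and conservation laws}, Phys. Lett. A 258 (1999), 197--204.

\bibitem[KK07]{KK07} A. I. Komech and A. A. Komech, \emph{Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field}, Arch. Ration. Mech. Anal. 185 (2007), 105--142.

\bibitem[KK23]{KK23} A. Komech and E. Kopylova, \emph{On the stability of solitons for the Maxwell--Lorentz equations with rotating particle}, Milan J. Math. 91 (2023).

\bibitem[KK24]{KK24} E. Kopylova and A. Komech, \emph{Global attraction to solitons for 2D Maxwell--Lorentz equations with spinning particle}, St. Petersburg Math. J. 35 (2024).

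\bibitem[KKS18]{KKS} A. Komech, E. Kopylova and H. Spohn, \emph{On global attractors and radiation damping for nonrelativistic particle coupled to scalar field}, St. Petersburg Math. J. 29 (2018); arXiv:1611.03272.

\bibitem[Kom16]{Kom} A. Komech, \emph{Attractors of Hamilton nonlinear PDEs}, Discrete Contin. Dyn. Syst. 36 (2016); arXiv:1409.2009.

\bibitem[KS98]{KS98} A. Komech and H. Spohn, \emph{Soliton-like asymptotics for a classical particle interacting with a scalar wave field}, Nonlinear Anal. 33 (1998), 13--24.

\bibitem[KS00]{KS00} A. Komech and H. Spohn, \emph{Long-time asymptotics for the coupled Maxwell--Lorentz equations}, Comm. Partial Differential Equations 25 (2000), 559--584.

\bibitem[KSK97]{KSK} A. Komech, H. Spohn and M. Kunze, \emph{Long-time asymptotics for a classical particle interacting with a scalar wave field}, Comm. Partial Differential Equations 22 (1997), 307--335.

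\bibitem[Kuj21]{Kuj} A. Kujanp\"a\"a, \emph{Recovering a Riemannian metric from Cherenkov radiation in inhomogeneous anisotropic medium}, arXiv:2106.05447.

\bibitem[Kun10]{Kun} M. Kunze, \emph{On the absence of radiationless motion for a rotating classical charge}, Adv. Math. 223 (2010), 1632--1665.

\bibitem[L\'eg19]{Leg} T. L\'eger, \emph{Scattering for a particle interacting with a Bose gas}, arXiv:1902.03012.

\bibitem[Sch03]{Sch} K. Schwarzschild, \emph{Zur Elektrodynamik III. Ueber die Bewegung des Elektrons}, Nachr. Ges. Wiss. G\"ottingen (1903), 245--278.

\bibitem[Sch33]{Scho} G. A. Schott, \emph{The electromagnetic field of a moving uniformly and rigidly electrified sphere and its radiationless orbits}, Phil. Mag. 15 (1933), 752--761.

\bibitem[Spo04]{Spo} H. Spohn, \emph{Dynamics of Charged Particles and Their Radiation Field}, Cambridge University Press, 2004.

\end{thebibliography}

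\end{document}
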